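\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\thehyp}{H\arabic{hyp}}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\Ff{\mathcal{F}}
\def\Oo{\mathcal{O}}
\def\Ii{\mathcal{I}}
\def\Jj{\mathcal{J}}
\def\Ss{\mathcal{S}_0}
\def\ii{\mathrm{i}}
\def\cc{\mathfrak{c}}
\def\one{\mathbf{1}}
\def\loc{\mathrm{loc}}

\begin{document}

\title{On the optimal regularity of the density of the stochastic heat equation with non-Lipschitz coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the law, at a fixed time and at finitely many points, of a solution to the one-dimensional stochastic heat equation with multiplicative space-time white noise. The coefficients may degenerate or fail to be Lipschitz, and uniqueness is not assumed. We prove that this law has a $C^\infty$ density wherever the coefficients are smooth and the noise coefficient $\sigma$ does not vanish. This covers the Wright--Fisher noise $\sqrt{u(1-u)}$ and the power noises $u^\gamma$, $0<\gamma<1$. When $\sigma$ is only locally $C^s$, for any non-integer $s>0$, the density is locally $C^s$, and this exponent is optimal. The drift needs no regularity if $s<3$, and $s-3$ derivatives otherwise. We also identify the singular part of the density. For $s<3$, the one-point density is the product of $|\sigma|^{-\cc}$ and a strictly smoother function, where $\cc\approx1.2026$ is an explicit Gaussian integral.

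\medskip
\noindent{\it Keywords.} Stochastic heat equation, Non-Lipschitz coefficients, Smooth density, H\"older regularity, Wright--Fisher noise.
\end{abstract}

\section{Introduction}

Results on the law of a parabolic stochastic PDE fall mostly into two groups. Malliavin calculus gives smooth densities, provided the solution can be differentiated with respect to the noise. Freezing the coefficients over a short time needs no such derivative, but has so far given absolute continuity or a small amount of regularity in $L^1$. In this paper we obtain the full, and optimal, regularity of the density without differentiating the solution.

We consider the equation
\begin{equation}\label{eq:SHE}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad (t,x)\in(0,T]\times\RR,
\end{equation}
where $\dot W$ is a space-time white noise. Given $t\in(0,T]$ and $x_1<\dots<x_d$, we are interested in the law $\mu$ of
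\[
U=(u(t,x_1),\dots,u(t,x_d)).
\]

For differentiable, globally Lipschitz coefficients, Pardoux and Zhang~\cite{PZ} established the absolute continuity of the one-point law. Bally and Pardoux~\cite{BP} obtained smooth joint densities for smooth coefficients with bounded derivatives and a uniformly non-degenerate noise. Mueller and Nualart~\cite{MN}, and later Chen, Hu and Nualart~\cite{CHN}, relaxed the non-degeneracy condition while keeping the global Lipschitz condition. Salins and Tindel~\cite{ST} proved the existence of a density for a class of non-Lipschitz reaction terms.

Less is known when $\sigma$ is not Lipschitz. Fournier and Printems~\cite{FP} compared the solution with a one-step Euler approximation, and obtained a one-point density on $\{\sigma\ne0\}$ for $\sigma$ H\"older of exponent greater than $\frac12$. Bally and Caramellino~\cite{BC} obtained joint densities for uniformly non-degenerate $\sigma$ with a logarithmic modulus of continuity. Debussche and Romito~\cite{DR} showed how such comparisons give regularity in the Besov spaces $B^a_{1,\infty}$. Their method was developed further by Sanz-Sol\'e and S\"u\ss~\cite{SS} and by Romito~\cite{Ro}. For finite-dimensional SDEs, De Marco~\cite{DM} derived local smoothness of the density from local assumptions on the coefficients.

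\subsubsection*{The equations of population dynamics}

The Wright--Fisher coefficient $\sigma(u)=\sqrt{u(1-u)}$ and the powers $\sigma(u)=u^\gamma$, $0<\gamma<1$, are smooth away from their zeros. The corresponding solutions are constructed by compactness (Shiga~\cite{Sh}, Mueller and Perkins~\cite{MuP}). Pathwise uniqueness holds for H\"older exponents above $\frac34$ (Mytnik and Perkins~\cite{MyP}) and may fail below this value (Mueller, Mytnik and Perkins~\cite{MMP}). A solution therefore cannot in general be treated as a function of the noise.

This leaves two questions which, as far as we know, have remained open. Do these solutions have smooth densities away from the zeros of $\sigma$? And if $\sigma$ has only finite regularity, what is the regularity of the density? Theorem~\ref{thm:main} answers both.

\subsubsection*{The singular part of the density}

For a scalar diffusion $dX=\sigma(X)dB$, the forward Kolmogorov equation shows that multiplying the density by $\sigma^2$ makes it smoother. No closed equation of this kind is available for $\mu$. We show that a similar statement nevertheless holds, with $2$ replaced by another exponent. Let $G_\tau$ be the centered Gaussian density of variance $\tau$, and set
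\begin{equation}\label{eq:c}
V(\tau,z)=\int_\RR|z+z'|\,G_\tau(z')\,dz',\qquad
\cc=4\int_\RR\frac{G_1(z)^2}{V(1,z)}\,dz .
\end{equation}
Numerically, $\cc\approx1.2026$. If $d=1$ and $\sigma\in C^s$ with $s<3$ non-integer, then the density $p$ is $C^s$ on $\{\sigma\neq 0\}$, while $|\sigma|^{\cc}p$ is $C^{s+\kappa}$ there for some $\kappa>0$.

\subsubsection*{Short-time expansion and change of measure}

As in \cite{FP,DR,BC,Ro}, we study $\mu$ at frequency $N$ by restarting the equation shortly before time $t$. We expand $U$ into a Gaussian term, a Wiener polynomial, and a term carrying the Taylor remainders of the coefficients. The polynomial makes no contribution at frequency $N$. A Girsanov transformation removes the stochastic integral from the last term, whose contribution can then be computed exactly to leading order.

Section~\ref{sec:sol} specifies the class of solutions. Section~\ref{sec:main} states the main results, and Section~\ref{sec:ex} gives examples, including those showing optimality. The short-time analysis is carried out in Section~\ref{sec:short}, and the main theorem is deduced in Section~\ref{sec:proof}. Three technical lemmas are proved in Appendix~\ref{sec:app}.

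\subsection{Notation}

We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable and $a\wedge a'$ for $\min(a,a')$. The letters $C,c$ denote positive constants whose values may vary. A quantity is $O(N^{-\infty})$ if it is $O(N^{-n})$ for every $n$ as $N\to\infty$. For non-integer $a>0$, $C^a$ is the usual H\"older space.

Let $\Ss(\RR^d)$ be the set of complex Schwartz functions $\varphi$ whose Fourier transform $\widehat\varphi(\xi)=\int e^{-\ii\xi\cdot v}\varphi(v)dv$ has compact support in $\RR^d\setminus\{0\}$. Such functions integrate every polynomial to zero. We put $\varphi_N=N^d\varphi(N\cdot)$. If $F$ is defined only near a compact set $K$, then $\varphi_N*F$ is computed on $K$ after multiplying $F$ by a smooth cutoff equal to one near $K$. The choice of cutoff changes the result by $O(N^{-\infty})$.

The next lemma is classical. Its second part is a pointwise form of Bony's paralinearization formula~\cite{Bo}.

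\begin{lem}\label{lem:LP}
Let $\Omega\subset\RR^d$ be open and let $a>0$ be non-integer.
\begin{itemize}
\item[(i)] Let $\nu$ be a finite signed measure on $\RR^d$, or a continuous function on $\Omega$. If $\varphi_N*\nu=O(N^{-a})$ locally uniformly in $\Omega$ for every $\varphi\in\Ss(\RR^d)$, then $\nu$ is given on $\Omega$ by a function in $C^a_\loc(\Omega)$.
\item[(ii)] Let $F\in C^a_\loc(\Omega;\RR^k)$, let $\Psi$ be smooth near $F(\Omega)$, and let $\varphi\in\Ss(\RR^d)$. Locally uniformly in $\Omega$,
\[
\varphi_N*F=O(N^{-a}),\qquad
\varphi_N*\Psi(F)=\nabla\Psi(F)\cdot(\varphi_N*F)+O(N^{-a-(a\wedge1)}).
\]
\end{itemize}
\end{lem}

\section{Solutions to \eqref{eq:SHE} and their increments}\label{sec:sol}

Let $\sigma,b$ be Borel functions and let $u_0$ be a bounded Borel function. By a solution we mean a predictable random field $u$, on some filtered probability space carrying an $(\Ff_r)$-white noise $W$, such that for each $(r,z)\in(0,T]\times\RR$, almost surely,
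\begin{equation}\label{eq:mild}
u(r,z)=G_r*u_0(z)+\int_0^r\!\!\int_\RR G_{r-r'}(z-z')\big\{b(u(r',z'))\,dz'dr'+\sigma(u(r',z'))\,W(dr',dz')\big\}.
\end{equation}
The filtration need not be generated by $W$. Our only global assumption is the following.

\begin{hyp}\label{H1}
For every $q<\infty$,
\[
\sup_{(r,z)\in(0,T]\times\RR}\big(\|\sigma(u(r,z))\|_q+\|b(u(r,z))\|_q\big)<\infty .
\]
\end{hyp}

We measure increments with
\[
\varrho(\tau,z)=(\sqrt\tau+|z|)^{1/2}.
\]
By \eqref{eq:c}, $c\varrho^2\le V\le\varrho^2$.

\begin{lem}\label{lem:incr}
Assume \ref{H1}. For every $q<\infty$, all $t/2\le r'\le r\le t$ and all $z,z'\in\RR$,
\[
\|u(r,z)-u(r',z')\|_q\le C_q\,\varrho(r-r',z-z').
\]
\end{lem}

\section{The density and its regularity}\label{sec:main}

Let $D\subset\RR$ be open and let $s>0$ be non-integer. The remaining hypotheses concern only the restrictions of the coefficients to $D$.

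\begin{hyp}\label{H2}
{\bf (For the noise coefficient.)} The function $\sigma$ belongs to $C^s_\loc(D)$ and does not vanish on $D$.
\end{hyp}

\begin{hyp}\label{H3}
{\bf (For regularity above order three.)} If $s>3$, then $b\in C^{s-3}_\loc(D)$.
\end{hyp}

If $s>3$, let $B$ be any function on $D$ with $B'''=b/\sigma^4$. If $s<3$, let $B=0$. In both cases
\[
\Theta:=\cc\log|\sigma|+8B\in C^s_\loc(D).
\]

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $u$ be any solution to \eqref{eq:SHE}, and assume \ref{H1}, \ref{H2} and \ref{H3}. For every $t\in(0,T]$ and $x_1<\dots<x_d$, the restriction of $\mu$ to $D^d$ has a density $p\in C^s_\loc(D^d)$. Moreover, for some $\kappa>0$ depending only on $s$,
\begin{equation}\label{eq:factor}
p(y)=\widetilde p(y)\prod_{j=1}^d|\sigma(y_j)|^{-\cc}\,e^{-8B(y_j)},\qquad \widetilde p\in C^{s+\kappa}_\loc(D^d).
\end{equation}
\end{theorem}

Applying the theorem for arbitrarily large $s$ gives the following.

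\begin{cor}\label{cor:smooth}
Assume \ref{H1}. If $\sigma$ and $b$ are $C^\infty$ on $D$ and $\sigma$ does not vanish on $D$, then $\mu$ has a $C^\infty$ density on $D^d$.
\end{cor}

Outside $D$ the coefficients may vanish or be discontinuous, and $\mu$ may have atoms outside $D^d$. If $\sigma$ is smooth and non-zero on $D$ and $b$ is merely measurable, the theorem gives $p\in C^s_\loc(D^d)$ for every $s<3$. We have not optimized $\kappa$, and we do not study the positivity of $p$ or its behavior at the boundary of $D^d$.

\section{Examples}\label{sec:ex}

\paragraph{Wright--Fisher noise.} Let $\sigma(u)=\sqrt{u(1-u)}$ and let $b$ be bounded on $[0,1]$ and smooth on $(0,1)$. The stochastic Fisher--KPP equation is an example. Every $[0,1]$-valued solution satisfies \ref{H1}, so $U$ has a $C^\infty$ density on $(0,1)^d$.

\paragraph{Power noise.} Let $\sigma(u)=|u|^\gamma$ with $0<\gamma<1$, and $b=0$. Solutions obtained by Lipschitz approximation from bounded initial data satisfy \ref{H1}, because the usual moment bounds depend only on the linear growth constant. For every solution satisfying \ref{H1}, signed or not, $U$ has a $C^\infty$ density on $(\RR\setminus\{0\})^d$.

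\paragraph{Optimality.} For non-integer $a>0$, consider the Weierstrass function
\[
w_a(y)=(2^a-1)\sum_{n\ge1}2^{-na}\cos(2^ny).
\]
It belongs to $C^a(\RR)$ and satisfies $|w_a|\le1$. If $\widehat\varphi$ is supported in $(\frac12,2)$ and $\widehat\varphi(1)=1$, then $|\varphi_{2^n}*w_a|=c\,2^{-na}$ everywhere. By Lemma~\ref{lem:LP}(ii), $w_a$ has no better H\"older regularity on any interval.

Take $d=1$, $D=\RR$, $u_0=0$, and either
\[
(\sigma,b)=(2+w_s,0),\qquad\text{or}\qquad(\sigma,b)=(1,w_{s-3})\ \text{ with } s>3.
\]
The coefficients are bounded and continuous, so a solution exists \cite{Sh,MyP} and satisfies \ref{H1}. On the non-empty open set $\{p>0\}$, \eqref{eq:factor} gives $\Theta=\log\widetilde p-\log p$. Hence, for $s'>s$, $p$ is not $C^{s'}$ on any interval in this set. Thus both exponents in \ref{H2} and \ref{H3} are optimal.

\paragraph{A check on the constant $8$.} This comparison is not used in the proofs. For $\sigma=1$ and $b=-P'$ with a confining potential $P$, the reversible measure has one-point density $p=\psi^2$, where $\psi$ is the ground state of $-\frac12\psi''+2P\psi=\lambda\psi$. It follows that $(\log p)'''=-8b$ up to smoother terms, in agreement with \eqref{eq:factor}.

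\section{Analysis of the solution over a short time interval}\label{sec:short}

Throughout this section we assume \ref{H1}, \ref{H2} and \ref{H3}, and we set
\[
\theta=s\wedge1,\qquad \kappa_0=\min\{\theta^2,|s-3|\},\qquad \epsilon=\frac{\kappa_0}{8(s+3)},\qquad \Theta_d(y)=\sum_{j=1}^d\Theta(y_j).
\]

\begin{prop}\label{prop:freq}
The measure $\mu$ has a continuous density $p$ on $D^d$. For every $\varphi\in\Ss(\RR^d)$, locally uniformly in $y\in D^d$,
\begin{equation}\label{eq:freq}
\varphi_N*\mu(y)=-p(y)\,\varphi_N*\Theta_d(y)+O(N^{-s-\epsilon\kappa_0/2}).
\end{equation}
\end{prop}

\subsection{Outline of the proof of Proposition \ref{prop:freq}}

Fix $\varphi\in\Ss(\RR^d)$ and a compact set $K\subset D$. All estimates below are uniform in $y\in K^d$ and hold for $N$ large. Put
\[
f(v)=\varphi_N(-v),\qquad \ell=N^{-1+\epsilon},\qquad h=N^{-1+2\epsilon},\qquad t_0=t-\ell^4,\qquad \sigma_j=\sigma(y_j).
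\]
Then $\varphi_N*\mu(y)=\EE f(U-y)$. The noise after time $t_0$ moves $U$ by an amount of order $\ell$, which is slightly larger than the wavelength $1/N$ of $f$.

Lemma~\ref{lem:exp} expands $U-y$ as $\Gamma+R+S$ up to a small error, with $\Gamma$ conditionally Gaussian and $R$ a Wiener polynomial. Lemma~\ref{lem:red} reduces $\EE f(U-y)$ to the expectation of $\nabla f(\Gamma)\cdot S$. A rough bound on this term already gives a H\"older continuous density (Lemma~\ref{lem:first}).

After a change of measure, the same term involves only $\Gamma$ and one increment of the Gaussian field, over a time lag of order $N^{-4}$. This lag is much shorter than $\ell^4$, so the increment is nearly independent of $\Gamma$. Integrating over the lag produces the constants $\cc$ and $8$.

\subsection{Expansion of the solution}

For $r\in[t_0,t]$, let $m(r,\cdot)=G_{r-t_0}*u(t_0,\cdot)$. By the stochastic Fubini theorem, \eqref{eq:mild} remains true with $m$ in place of $G_r*u_0$ and with the integrals starting at $t_0$. In particular,
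\begin{equation}\label{eq:um}
\|u(r,z)-m(r,z)\|_q\le C_q\ell .
\end{equation}
We work on the $\Ff_{t_0}$-measurable event
\[
A=\{|m(t,x_j)-y_j|\le h\ \text{ for } j=1,\dots,d\}.
\]
On $A^c$, either $|U-y|\ge h/2$, or $|U_j-m(t,x_j)|\ge h/2$ for some $j$. By \eqref{eq:um}, the second possibility has probability $O(N^{-\infty})$. Therefore
\begin{equation}\label{eq:Ac}
\EE\big[\one_{A^c}(1+N|U-y|)^{-n}\big]\le C_nN^{-2\epsilon n}\qquad\text{for every }n.
\end{equation}

Choose disjoint open intervals $I_j\ni x_j$. Enlarge the filtered space with white noises $\widetilde W^1,\dots,\widetilde W^d$, independent of each other and of everything else. Then
\[
W^j=\one_{I_j}W+\one_{I_j^c}\widetilde W^j,\qquad j=1,\dots,d,
\]
are independent white noises.

Fix $j$. For a predictable field $X$ on $[t_0,t]\times\RR$, put
\[
\Ii X(r,z)=\int_{t_0}^r\!\!\int_\RR G_{r-r'}(z-z')X(r',z')\,W^j(dr',dz'),
\]
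and define $\Jj X$ in the same way with $dz'dr'$ in place of $W^j$. Let $\langle z\rangle=1+|z-x_j|/\ell^2$. We write $X=\Oo(\lambda)$ if there is an $n$ such that, for every $q<\infty$,
\[
\|\one_AX(r,z)\|_q\le C_q\,\lambda\,\langle z\rangle^n\qquad\text{on }[t_0,t]\times\RR .
\]
For a random variable, the same notation is used without the weight. By H\"older's inequality these bounds can be multiplied. Since $A\in\Ff_{t_0}$ and $\langle z'\rangle\le\langle z\rangle(1+|z-z'|/\ell^2)$, the Burkholder and Minkowski inequalities give
\begin{equation}\label{eq:rules}
X=\Oo(\lambda)\quad\Longrightarrow\quad \Ii X=\Oo(\ell\lambda),\quad \Jj X=\Oo(\ell^4\lambda).
\end{equation}

Choose a compactly supported $\bar\sigma\in C^s(\RR)$ equal to $\sigma$ near $K$. If $s>3$, choose $\bar b\in C^{s-3}(\RR)$ in the same way. If $s<3$, put $\bar b=0$. Write
\[
\bar\sigma(y_j+\alpha)=T_\sigma(\alpha)+\rho_\sigma(\alpha),\qquad
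\bar b(y_j+\alpha)=T_b(\alpha)+\rho_b(\alpha),
\]
where $T_\sigma$ and $T_b$ are the Taylor polynomials of degrees $\lfloor s\rfloor$ and $\lfloor s-3\rfloor$, with $T_b=\rho_b=0$ if $s<3$. For $(\rho,a)=(\rho_\sigma,s)$, and for $(\rho,a)=(\rho_b,s-3)$ when $s>3$, we have $\rho(0)=0$ and
\begin{equation}\label{eq:rho}
|\rho(\alpha)-\rho(\alpha')|\le C|\alpha-\alpha'|^{a\wedge1}(|\alpha|+|\alpha'|)^{a-(a\wedge1)},\qquad \alpha,\alpha'\in\RR.
\end{equation}
Finally, define
\[
g_j=m-y_j+\sigma_j\Ii1,\qquad \Gamma_j=g_j(t,x_j),\qquad S_j=\big(\Ii\rho_\sigma(g_j)+\Jj\rho_b(g_j)\big)(t,x_j).
\]
Given $\Ff_{t_0}$, the coordinates of $\Gamma$ are independent and Gaussian, with variances $\sigma_j^2\ell^2/\sqrt\pi$.

We call a random variable a \emph{Wiener polynomial} if, given $\Ff_{t_0}$, it lies in a finite sum of Wiener chaoses of $(W^1,\dots,W^d)$ on $(t_0,t]$, with degree bounded independently of $N$ and $y$.

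\begin{lem}\label{lem:exp}
There is a vector $R$ of Wiener polynomials such that
\[
U-y=\Gamma+R+S+\Oo(h^{1+s+\kappa_0}),\qquad R=\Oo(h^2),\qquad S=\Oo(h^{1+s}).
\]
In particular, $U-y-\Gamma=\Oo(h^{1+\theta})=\Oo(N^{-1-\epsilon})$.
\end{lem}

\begin{proof}
Fix $j$, and put $v=u-y_j$ and $g=g_j$. By Lemma~\ref{lem:incr}, \eqref{eq:um} and the definition of $A$, the fields $v$, $m-y_j$ and $g$ are $\Oo(h)$. The bound on $S$ follows from \eqref{eq:rules} and \eqref{eq:rho}.

For every $n$,
\[
|\sigma(u)-\bar\sigma(u)|\le C_n|v|^n(1+|\sigma(u)|)=\Oo(h^n),
\]
and the same holds for $b-\bar b$ if $s>3$. Since $\one_{I_j^c}(z)\le C_n\ell^{2n}\langle z\rangle^n$, replacing $W$ by $W^j$ also costs $\Oo(h^n)$. If $s<3$, the whole drift term is $\Oo(h^4)$, and $4\ge1+s+\kappa_0$. In all cases,
\begin{equation}\label{eq:v}
v=m-y_j+\Ii\big[T_\sigma(v)+\rho_\sigma(v)\big]+\Jj\big[T_b(v)+\rho_b(v)\big]+\Oo(h^{1+s+\kappa_0}).
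\end{equation}
As $\bar\sigma$ is $\theta$-H\"older, this gives $v-g=\Oo(h^{1+\theta})$.

Set $v^0=g$ and $v^{n+1}=m-y_j+\Ii T_\sigma(v^n)+\Jj T_b(v^n)$. By induction, each $v^n(r,z)$ is a Wiener polynomial, and $v^n-g=\Oo(h^2)$. Subtracting from \eqref{eq:v}, we get
\begin{equation}\label{eq:picard}
\begin{aligned}
v-v^{n+1}={}&\Ii\big[T_\sigma(v)-T_\sigma(v^n)\big]+\Jj\big[T_b(v)-T_b(v^n)\big]\\
&+\Ii\rho_\sigma(v)+\Jj\rho_b(v)+\Oo(h^{1+s+\kappa_0}).
\end{aligned}
\end{equation}
If $v-v^n=\Oo(\lambda)$, the first line on the right is $\Oo(h\lambda)$. The second line is $\Oo(h^{1+s})$. Hence $v-v^n=\Oo(h^{n+1}+h^{1+s})$. For $n=\lceil s\rceil$, the first line is therefore $\Oo(h^{2+s})$.

By \eqref{eq:rho} and the bound on $v-g$,
\[
\rho_\sigma(v)-\rho_\sigma(g)=\Oo(h^{s+\theta^2}),\qquad
\rho_b(v)-\rho_b(g)=\Oo(h^{s-3+((s-3)\wedge1)})\quad\text{if }s>3.
\]
So $v$ may be replaced by $g$ in the second line of \eqref{eq:picard}. The expansion follows with $R_j=(v^{\lceil s\rceil+1}-g)(t,x_j)$. The last assertion uses $\epsilon\le\theta/24$.
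\end{proof}

\subsection{Removing the polynomial term}

For $\beta\in[0,d]$, consider the property
\begin{equation}\label{eq:M}
\mu(\{y':|y'-y|\le r\})\le Cr^{d-\beta}\quad\text{for all $r>0$, locally uniformly in $y\in D^d$}.\tag{$M_\beta$}
\end{equation}
It holds trivially for $\beta=d$. Put
\[
\omega=N^d(1+N|U-y|)^{-d-1}.
\]
Under \eqref{eq:M}, summing over dyadic annuli gives $\EE\omega\le CN^\beta$. Since $\omega\le N^d$, H\"older's inequality with a large exponent on $X$ yields
\begin{equation}\label{eq:weight}
X=\Oo(\lambda)\quad\Longrightarrow\quad \EE[\one_A\,\omega\,|X|]\le C_\eta\,\lambda N^{\beta+\eta}\quad\text{for every }\eta>0.
\end{equation}
Also, because $\varphi$ is a Schwartz function, for all $k,n$ and all $Y\in\RR^d$,
\begin{equation}\label{eq:schwartz}
(1+N|Y|)^n\,|\nabla^kf(Y)|\le C_{k,n}\,N^k\,\omega\,(1+N|Y-(U-y)|)^{d+1}.
\end{equation}

\begin{lem}\label{lem:red}
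Under \eqref{eq:M},
\[
\varphi_N*\mu(y)=\EE[\one_A\nabla f(\Gamma)\cdot S]+O(N^{\beta-s-\kappa_0/2}),
\]
and the expectation on the right is $O(N^{\beta-s/2})$.
\end{lem}

\begin{proof}
By \eqref{eq:Ac}, we may insert $\one_A$ in $\EE f(U-y)$. Apply Taylor's formula and Lemma~\ref{lem:exp}. All intermediate points lie within $\Oo(1/N)$ of $U-y$, so \eqref{eq:schwartz} gives
\[
|f(U-y)-f(\Gamma+R)-\nabla f(\Gamma)\cdot S|\le\omega\,\Oo\big(Nh^{1+s+\kappa_0}+N^2h^{2+s+\theta}\big).
\]
Both terms in the parentheses are at most $(Nh)^{s+3}N^{-s-\kappa_0}=N^{-s-3\kappa_0/4}$. By \eqref{eq:weight}, this error has the required size. In the same way,
\[
|\nabla f(\Gamma)\cdot S|\le\omega\,\Oo(Nh^{1+s}),\qquad Nh^{1+s}\le N^{-3s/4},
\]
which proves the second assertion.

It remains to show that $\EE[\one_Af(\Gamma+R)]=O(N^{-\infty})$. Expand $f$ around $\Gamma$ to order $n-1$. The expectation of the remainder is $O(N^d(Nh^2)^n)$, and $Nh^2=N^{-1+4\epsilon}$. Since $n$ is arbitrary, it suffices to treat each term $\EE[\one_A\partial^\alpha f(\Gamma)Q]$, where $\alpha$ is a multi-index and $Q=R^\alpha$.

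Let $\xi/N$ belong to the support of $\widehat\varphi$. The conditional variance $\Sigma^2$ of $\xi\cdot\Gamma$ is then of order $N^{2\epsilon}$. Given $\Ff_{t_0}$, the projection of $e^{-\ii\xi\cdot\Gamma}$ on the $k$-th chaos has $L^2$ norm $e^{-\Sigma^2/2}\Sigma^k/\sqrt{k!}$. As $Q$ is a Wiener polynomial,
\[
\big|\EE[\one_Ae^{-\ii\xi\cdot\Gamma}Q]\big|\le Ce^{-cN^{2\epsilon}}\|\one_AQ\|_2 .
\]
Fourier inversion of $\partial^\alpha f$ completes the proof.
\end{proof}

\begin{lem}\label{lem:first}
Property $(M_0)$ holds, and $\mu$ has a density $p\in C^{\theta/2}_\loc(D^d)$.
\end{lem}

\begin{proof}
Assume \eqref{eq:M}. By Lemma~\ref{lem:red}, for every $\varphi\in\Ss(\RR^d)$,
\begin{equation}\label{eq:boot}
\varphi_N*\mu=O(N^{\beta-s/2})\quad\text{locally uniformly in }D^d.
\end{equation}
Let $\widehat\chi$ be smooth, compactly supported and equal to one on the unit ball. Then $\chi-\chi_{1/2}\in\Ss(\RR^d)$. Summing \eqref{eq:boot} over dyadic scales gives, for dyadic $N$,
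\[
\chi_N*\mu=O(N^{\beta'})\quad\text{locally uniformly in }D^d,\qquad \beta'=\max\{\beta-s/3,0\}.
\]
Moreover, $|\chi_N*\mu|\le CN^d$ on all of $\RR^d$.

Take a Schwartz function $\vartheta\ge0$ with $\vartheta(0)>0$ and $\widehat\vartheta$ supported in the unit ball. Then $\vartheta_N*\mu=\vartheta_N*(\chi_N*\mu)=O(N^{\beta'})$ locally uniformly in $D^d$. This implies $(M_{\beta'})$.

Starting from $\beta=d$, we reach $\beta=0$ in finitely many steps. The regularity of $p$ then follows from \eqref{eq:boot} and Lemma~\ref{lem:LP}(i).
\end{proof}

\subsection{Change of measure}

The stochastic integral in $S$ is removed by Bismut's form of the Girsanov argument~\cite{Bi}. It is applied to $\Gamma$, which is affine in the noise, so the integrand is never differentiated.

\begin{lem}\label{lem:girs}
Let $X$ be predictable with $\EE\int_{t_0}^t\int_\RR X^2<\infty$, and let $F$ be a Schwartz function on $\RR^d$. Then
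\[
\EE\Big[F(\Gamma)\int_{t_0}^t\!\!\int_\RR X\,dW^j\Big]
=\sigma_j\int_{t_0}^t\!\!\int_\RR G_{t-r}(x_j-z)\,\EE[\partial_jF(\Gamma)X(r,z)]\,dz\,dr .
\]
\end{lem}

\begin{proof}
By $L^2$ approximation, assume that $X$ is bounded and has compact support. Put
\[
H=\sigma_j\iint G_{t-r}(x_j-z)X(r,z)\,dz\,dr,\qquad
\mathcal Z_\lambda=\exp\Big\{\lambda\iint X\,dW^j-\frac{\lambda^2}2\iint X^2\Big\}.
\]
The measure with density $\mathcal Z_\lambda$ agrees with the original one on $\Ff_{t_0}$. Under it, $dW^j-\lambda X\,dz\,dr$ and the $dW^k$, $k\neq j$, are independent white noises. Hence $\EE[\mathcal Z_\lambda F(\Gamma-\lambda He_j)]=\EE F(\Gamma)$, where $e_j$ is the $j$-th basis vector. Differentiate at $\lambda=0$.
\end{proof}

Set $\Delta=\Delta_j(\tau,z)=g_j(t-\tau,x_j+z)-\Gamma_j$. Lemma~\ref{lem:girs}, with $F=\partial_jf$ and $X(r,z)=\one_AG_{t-r}(x_j-z)\rho_\sigma(g_j(r,z))$, gives
\begin{equation}\label{eq:after}
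\begin{aligned}
\EE[\one_A\partial_jf(\Gamma)S_j]
={}&\sigma_j\int_0^{\ell^4}\!\!\int_\RR G_\tau(z)^2\,\EE\big[\one_A\partial_j^2f(\Gamma)\rho_\sigma(\Gamma_j+\Delta)\big]\,dz\,d\tau\\
&+\int_0^{\ell^4}\!\!\int_\RR G_\tau(z)\,\EE\big[\one_A\partial_jf(\Gamma)\rho_b(\Gamma_j+\Delta)\big]\,dz\,d\tau .
\end{aligned}
\end{equation}
The next lemma, proved in Appendix~\ref{sec:app}, separates $\Delta$ from $\Gamma$.

\begin{lem}\label{lem:dec}
There is $c_0>0$ such that, whenever $0<\varrho(\tau,z)\le c_0\ell$, there exists a standard Gaussian variable $\zeta$, independent of $(\Ff_{t_0},\Gamma)$, with
\[
\big\|\Delta-\sigma_j\sqrt{V(\tau,z)}\,\zeta\big\|_q\le C_q\,\varrho(\tau,z)^2/\ell\qquad\text{for every }q<\infty.
\]
\end{lem}

\subsection{Proof of Proposition \ref{prop:freq}}

By Lemmas~\ref{lem:red} and \ref{lem:first}, we may take $\beta=0$, and it remains to evaluate \eqref{eq:after}. We treat its two integrals together by writing
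\[
(k,\rho,a,F)=(2,\rho_\sigma,s,\bar\sigma)\qquad\text{or}\qquad(k,\rho,a,F)=(1,\rho_b,s-3,\bar b).
\]
The second case occurs only for $s>3$. In both cases $a\wedge1\ge\kappa_0$.

Let $L=(\log N)^2$ and $\mathcal R=\{(\tau,z):\varrho(\tau,z)\le L/N\}$. Then
\begin{equation}\label{eq:size}
N^{k-a}\iint_{\mathcal R}G_\tau(z)^k\,dz\,d\tau\le CN^{k-a}(L/N)^{6-2k}\le CL^4N^{-s}.
\end{equation}

\paragraph{Restriction to $\mathcal R$.} The variable $\one_A\rho(\Gamma_j+\Delta)$ is $\Ff_{t-\tau}$-measurable, and its $L^1$ norm is at most $C\langle x_j+z\rangle^n$. Given $\Ff_{t-\tau}$, the coordinates of $\Gamma$ are independent Gaussian variables with variances of order $\sqrt\tau$. Fourier inversion gives
\[
\big|\EE[\partial_j^kf(\Gamma)\mid\Ff_{t-\tau}]\big|\le CN^{d+k}e^{-cN^2\sqrt\tau}.
\]
Outside $\mathcal R$, either $N^2\sqrt\tau\ge L$ or $|z|\ge(L-1)\sqrt\tau$. In the first case the exponential above is $O(N^{-\infty})$. In the second, $G_\tau(z)\le Ce^{-cL^2}G_{2\tau}(z)$. So the complement of $\mathcal R$ contributes $O(N^{-\infty})$ to \eqref{eq:after}.

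\paragraph{Decoupling on $\mathcal R$.} Let $(\tau,z)\in\mathcal R$ and $V=V(\tau,z)$. Lemma~\ref{lem:dec} gives
\[
\sigma_j\sqrt V\zeta=\Oo(L/N),\qquad \Delta-\sigma_j\sqrt V\zeta=\Oo(L^2N^{-1-\epsilon}).
\]
We modify $\EE[\one_A\partial_j^kf(\Gamma)\rho(\Gamma_j+\Delta)]$ in four steps. Here $\eta>0$ is arbitrarily small, and $N^\eta$ absorbs powers of $L$.
\begin{enumerate}
\item Replace $\Delta$ by $\sigma_j\sqrt V\zeta$. By \eqref{eq:rho}, \eqref{eq:schwartz} and \eqref{eq:weight}, the error is $O(N^{k-a-\epsilon\kappa_0+\eta})$.
\item Replace $\zeta$ by a standard Gaussian variable $\zeta'$ independent of everything else. This changes nothing, because $\zeta$ is independent of $(\one_A,\Gamma)$.
\item Replace $\Gamma$ by $U-y$ in both factors. Their difference is $\Oo(N^{-1-\epsilon})$ by Lemma~\ref{lem:exp}. The mean value theorem for $\partial_j^kf$ and the estimates of step 1 give the same error as in step 1.
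\item Remove $\one_A$ by \eqref{eq:Ac}, and replace the law of $U-y$ by $p(y)\,dv$. The function being integrated is bounded by $C_nL^aN^{d+k-a}(1+N|v|)^{-n}$ for every $n$. Since $p$ is $C^{\theta/2}$ near $y$, the error is $O(N^{k-a-\theta/2+\eta})$.
\end{enumerate}
Thus, uniformly on $\mathcal R$,
\begin{equation}\label{eq:decoupled}
\EE[\one_A\partial_j^kf(\Gamma)\rho(\Gamma_j+\Delta)]
=p(y)\int_{\RR^d}\partial_j^kf(v)\,\EE\rho(v_j+\sigma_j\sqrt V\zeta')\,dv+O(N^{k-a-\epsilon\kappa_0+\eta}).
\end{equation}
By \eqref{eq:size}, the error term contributes $O(N^{-s-\epsilon\kappa_0/2})$ to \eqref{eq:after}.

\paragraph{Computation of the constants.} Define $\psi^j\in\Ss(\RR)$ by $\widehat{\psi^j}(\xi)=\widehat\varphi(\xi e_j)$. Since $\partial_j^kf$ integrates polynomials to zero, we may replace $\rho$ by $F(y_j+\cdot)$ in the integral in \eqref{eq:decoupled}. This integral then equals
\[
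\frac1{2\pi}\int_\RR(-\ii\xi)^k\,e^{-\sigma_j^2\xi^2V(\tau,z)/2}\,\widehat{\psi^j}(\xi/N)\,\widehat F(\xi)\,e^{\ii\xi y_j}\,d\xi .
\]
We multiply by $G_\tau(z)^k$ and integrate over $\mathcal R$. Since $V\ge c\varrho^2$ and $|\xi|\ge cN$, the integration can be extended to $(0,\infty)\times\RR$ with an error $O(N^{-\infty})$.

Put $V_1=V(1,\cdot)$, so that $V(\tau,\sqrt\tau z)=\sqrt\tau\,V_1(z)$. Rescaling $z$ and integrating in $\tau$ first, we find
\begin{align*}
\int_0^\infty\!\!\int_\RR G_\tau(z)^2e^{-\sigma_j^2\xi^2V(\tau,z)/2}\,dz\,d\tau&=\frac4{\sigma_j^2\xi^2}\int_\RR\frac{G_1^2}{V_1}=\frac{\cc}{\sigma_j^2\xi^2},\\
\int_0^\infty\!\!\int_\RR G_\tau(z)\,e^{-\sigma_j^2\xi^2V(\tau,z)/2}\,dz\,d\tau&=\frac8{\sigma_j^4\xi^4}\int_\RR\frac{G_1}{V_1^2}=\frac8{\sigma_j^4\xi^4}.
\end{align*}
For the last equality, $V_1-zV_1'=2G_1$ gives $(z/V_1)'=2G_1/V_1^2$, and $z/V_1\to\pm1$ as $z\to\pm\infty$.

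Let $\widetilde\psi^j\in\Ss(\RR)$ have third derivative $\psi^j$. Using $-\ii\xi/\xi^4=-(\ii\xi)^{-3}$, we obtain
\begin{equation}\label{eq:linear}
\EE[\one_A\partial_jf(\Gamma)S_j]
=-p(y)\Big\{\frac{\cc}{\sigma_j}\,\psi^j_N*\bar\sigma(y_j)+\frac8{\sigma_j^4N^3}\,\widetilde\psi^j_N*\bar b(y_j)\Big\}+O(N^{-s-\epsilon\kappa_0/2}).
\end{equation}

\paragraph{Identification of $\Theta$.} By Lemma~\ref{lem:LP}(ii),
\[
\psi^j_N*(\log|\sigma|)(y_j)=\sigma_j^{-1}\psi^j_N*\bar\sigma(y_j)+O(N^{-s-\kappa_0}).
\]
If $s>3$, apply the same lemma to the pair $(b,\sigma)$ with exponent $s-3$, and use $\widetilde\psi^j_N*\sigma=O(N^{-s})$. This gives
\[
\psi^j_N*B(y_j)=N^{-3}\,\widetilde\psi^j_N*(b/\sigma^4)(y_j)+O(N^{-\infty})
=\sigma_j^{-4}N^{-3}\,\widetilde\psi^j_N*\bar b(y_j)+O(N^{-s-\kappa_0}).
\]
The expression in braces in \eqref{eq:linear} is therefore $\psi^j_N*\Theta(y_j)+O(N^{-s-\kappa_0})$. Finally,
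\[
\sum_{j=1}^d\psi^j_N*\Theta(y_j)=\varphi_N*\Theta_d(y)+O(N^{-\infty}),
\]
and Lemma~\ref{lem:red} yields \eqref{eq:freq}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Since $\Theta_d\in C^s_\loc(D^d)$, the right-hand side of \eqref{eq:freq} is locally $O(N^{-s})$. Lemma~\ref{lem:LP}(i) gives $p\in C^s_\loc(D^d)$.

Set $\widetilde p=p\,e^{\Theta_d}$. We can now apply Lemma~\ref{lem:LP}(ii) to the pair $(p,\Theta_d)$. Together with \eqref{eq:freq}, it shows that for every $\varphi\in\Ss(\RR^d)$, locally uniformly in $D^d$,
\[
\varphi_N*\widetilde p=e^{\Theta_d}\big(\varphi_N*p+p\,\varphi_N*\Theta_d\big)+O(N^{-s-\theta})=O(N^{-s-\epsilon\kappa_0/2}).
\]
Choose $\kappa\in(0,\epsilon\kappa_0/2]$ with $s+\kappa$ non-integer. Lemma~\ref{lem:LP}(i) gives $\widetilde p\in C^{s+\kappa}_\loc(D^d)$, which is \eqref{eq:factor}.\qed

\appendix
\section{Proof of Lemmas \ref{lem:LP}, \ref{lem:incr} and \ref{lem:dec}}\label{sec:app}

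\paragraph{Proof of Lemma \ref{lem:LP}.} For (i), fix a closed ball in $\Omega$. Take $\chi$ as in the proof of Lemma~\ref{lem:first}, and put $\varphi=\chi-\chi_{1/2}$ and $\nu_n=\varphi_{2^n}*\nu$. Then $\nu=\chi*\nu+\sum_{n\ge1}\nu_n$ as distributions, and $\chi*\nu$ is smooth.

The hypothesis applies to all derivatives of $\varphi$, so $|\nabla^k\nu_n|\le C_k2^{n(k-a)}$ on the ball. The series therefore converges in $C^k$ for $k=\lfloor a\rfloor$. Moreover,
\[
\sum_n|\nabla^k\nu_n(y)-\nabla^k\nu_n(y')|\le C\sum_n2^{n(k-a)}\big(1\wedge2^n|y-y'|\big)\le C|y-y'|^{a-k}.
\]

For (ii), write $F(y+v)=T(v)+\rho(v)$, where $T$ is the Taylor polynomial at $y$ and $|\rho(v)|\le C|v|^a$. For small $v$ we have $T(v)-F(y)=O(|v|)$, and hence
\[
\Psi(F(y+v))=\Psi(T(v))+\nabla\Psi(F(y))\cdot\rho(v)+O(|v|^{a+(a\wedge1)}).
\]
Near zero, $\Psi(T(v))$ is a polynomial up to $O(|v|^{a+1})$, locally uniformly in $y$. Integrate both expansions against $\varphi_N(-v)$. Polynomials contribute zero, and the region $|v|\ge c$ contributes $O(N^{-\infty})$. Both estimates follow.\qed

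\paragraph{A covariance formula.} Let $Z$ solve \eqref{eq:SHE} with $b=0$ and $\sigma=1$, starting from zero at time $r-\delta$. For $0\le\tau\le\delta$, put $\Xi=Z(r-\tau,x+z)-Z(r,x)$. Since $\partial_\tau V=G_\tau$, It\^o's isometry gives
\[
\EE[Z(r-\tau,x+z)Z(r,x)]=\tfrac12\big[V(2\delta-\tau,z)-V(\tau,z)\big].
\]
Consequently,
\begin{equation}\label{eq:cov}
\begin{aligned}
\EE[\Xi\,Z(r,x)]&=\tfrac12\big[V(2\delta-\tau,z)-V(2\delta,0)-V(\tau,z)\big],\\
\EE[\Xi^2]&=V(\tau,z)+\tfrac12\big[V(2\delta,0)+V(2\delta-2\tau,0)-2V(2\delta-\tau,z)\big].
\end{aligned}
\end{equation}

\paragraph{Proof of Lemma \ref{lem:incr}.} The function $V(\cdot,0)$ is concave and $V(\cdot,z)\ge V(\cdot,0)$. So \eqref{eq:cov} gives $\EE[\Xi^2]\le V(\tau,z)\le\varrho(\tau,z)^2$. By \ref{H1} and the Burkholder and Minkowski inequalities, the increment of the stochastic integral in \eqref{eq:mild} has $L^q$ norm at most $C_q\|\Xi\|_2$.

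For the drift and the initial condition, use
\[
\|G_{a+\tau}(\cdot+z)-G_a\|_{L^1}\le C\big(1\wedge a^{-1/2}\varrho(\tau,z)^2\big)\le Ca^{-1/4}\varrho(\tau,z).
\]
The factor $a^{-1/4}$ is integrable on $(0,T)$ and bounded for $a\ge t/2$. The drift over the remaining time interval contributes at most $C_q\tau$.\qed

\paragraph{Proof of Lemma \ref{lem:dec}.} Take $Z=\Ii1$, $(r,x)=(t,x_j)$ and $\delta=\ell^4$. Write $\varrho=\varrho(\tau,z)$ and assume $\varrho\le\ell/2$. Then
\[
\Delta=m(t-\tau,x_j+z)-m(t,x_j)+\sigma_j\Xi .
\]
The kernel $G_{\delta-\tau}(z'-z)-G_\delta(z')$ has integral zero and is bounded in absolute value by $C\varrho^2\ell^{-2}G_{4\delta}(z')$. Integrating it against $u(t_0,x_j+z')-u(t_0,x_j)$ and using Lemma~\ref{lem:incr}, we get
\[
\|m(t-\tau,x_j+z)-m(t,x_j)\|_q\le C_q\varrho^2/\ell .
\]

For times between $\delta$ and $2\delta$, both $\partial_\tau V$ and $\partial_z^2V$ are bounded by $C\ell^{-2}$, and $V$ is even in $z$. Therefore \eqref{eq:cov} gives
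\[
|\EE[\Xi\,Z(t,x_j)]|\le C\varrho^2,\qquad |\EE[\Xi^2]-V(\tau,z)|\le C\varrho^4/\ell^2 .
\]
Let $\Xi^\perp$ be the component of $\Xi$ orthogonal to $Z(t,x_j)$. Since $\|Z(t,x_j)\|_2^2=\ell^2/\sqrt\pi$,
\[
\|\Xi-\Xi^\perp\|_2\le C\varrho^2/\ell,\qquad \big|\|\Xi^\perp\|_2^2-V(\tau,z)\big|\le C\varrho^4/\ell^2 .
\]
As $V\ge c\varrho^2$, we have $\Xi^\perp\ne0$ when $c_0$ is small enough. The variable $\zeta=\Xi^\perp/\|\Xi^\perp\|_2$ is a Wiener integral against $W^j$ on $(t_0,t]$, orthogonal to $Z(t,x_j)$. It is thus independent of $(\Ff_{t_0},\Gamma)$. Finally, $\Xi-\sqrt{V(\tau,z)}\,\zeta$ is centered Gaussian with $L^2$ norm at most $C\varrho^2/\ell$, which gives the bound for every $q$.\qed

\small
\begin{thebibliography}{99}

\bibitem{BC} V.~Bally and L.~Caramellino. Convergence and regularity of probability laws by using an interpolation method. {\em Ann. Probab.}, 45, 2017.

\bibitem{BP} V.~Bally and E.~Pardoux. Malliavin calculus for white noise driven parabolic SPDEs. {\em Potential Anal.}, 9, 1998.

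\bibitem{Bi} J.-M.~Bismut. Martingales, the Malliavin calculus and hypoellipticity under general H\"ormander's conditions. {\em Z. Wahrsch. Verw. Gebiete}, 56, 1981.

\bibitem{Bo} J.-M.~Bony. Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires. {\em Ann. Sci. \'Ecole Norm. Sup.}, 14, 1981.

\bibitem{CHN} L.~Chen, Y.~Hu, and D.~Nualart. Regularity and strict positivity of densities for the nonlinear stochastic heat equation. {\em Mem. Amer. Math. Soc.}, 273, 2021.

\bibitem{DR} A.~Debussche and M.~Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. {\em Probab. Theory Related Fields}, 158, 2014.

\bibitem{DM} S.~De~Marco. Smoothness and asymptotic estimates of densities for SDEs with locally smooth coefficients and applications to square root-type diffusions. {\em Ann. Appl. Probab.}, 21, 2011.

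\bibitem{FP} N.~Fournier and J.~Printems. Absolute continuity for some one-dimensional processes. {\em Bernoulli}, 16, 2010.

\bibitem{MMP} C.~Mueller, L.~Mytnik, and E.~Perkins. Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients. {\em Ann. Probab.}, 42, 2014.

\bibitem{MN} C.~Mueller and D.~Nualart. Regularity of the density for the stochastic heat equation. {\em Electron. J. Probab.}, 13, 2008.

\bibitem{MuP} C.~Mueller and E.~Perkins. The compact support property for solutions to the heat equation with noise. {\em Probab. Theory Related Fields}, 93, 1992.

\bibitem{MyP} L.~Mytnik and E.~Perkins. Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case. {\em Probab. Theory Related Fields}, 149, 2011.

\bibitem{PZ} E.~Pardoux and T.~Zhang. Absolute continuity of the law of the solution of a parabolic SPDE. {\em J. Funct. Anal.}, 112, 1993.

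\bibitem{Ro} M.~Romito. A simple method for the existence of a density for stochastic evolutions with rough coefficients. {\em Electron. J. Probab.}, 23, 2018.

\bibitem{ST} M.~Salins and S.~Tindel. Regularity of the law of solutions to the stochastic heat equation with non-Lipschitz reaction term. {\em Stochastic Process. Appl.}, 168, 2024.

\bibitem{SS} M.~Sanz-Sol\'e and A.~S\"u\ss. Absolute continuity for SPDEs with irregular fundamental solution. {\em Electron. Commun. Probab.}, 20, 2015.

\bibitem{Sh} T.~Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. {\em Canad. J. Math.}, 46, 1994.

\end{thebibliography}
\end{document}
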